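\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\artanh}{artanh}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\title[The Plateau--Douglas problem for two convex contours]{On the Plateau--Douglas problem for two convex contours:\\ an exact existence criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which pairs of smooth, positively curved convex curves in parallel planes bound a connected minimal surface. The condition is necessary and sufficient, and it consists of linear inequalities for the minimum of the two support functions. The same condition decides whether two arbitrary disjoint compact convex sets of $\R^3$ can be joined by minimal surfaces. In particular, solvability is preserved by Minkowski combinations.

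We then deduce that two boundary contours of arbitrary shape and position, at distance $r$ and with diameters $d_1,d_2$, can bound a connected minimal surface in $\R^3$ only if $r^2\le\frac{12}{25}(d_1^2+d_2^2)$. For annuli in $\R^n$ we prove $r^2<\frac12(d_1^2+d_2^2)$, and $\frac12$ is the best constant independent of $n$.
\end{abstract}

\maketitle

\noindent\textbf{MSC Codes (2020):} Primary: 53A10, 49Q05. Secondary: 31B05, 35R35, 52A15.

\section{Introduction}

\noindent Throughout the paper $M$ is a compact connected Riemannian surface with non-empty boundary. It may have any genus and need not be orientable. A \emph{minimal surface} is a non-constant continuous map $X:M\to\R^n$ which is harmonic and weakly conformal in the interior, so branch points and self-intersections are allowed. We take $n=3$ unless otherwise stated. We say that $X$ \emph{joins} two sets $A_1,A_2$ if $\pa M=\pa_1M\sqcup\pa_2M$, where each $\pa_iM$ is a non-empty union of boundary components and $X(\pa_iM)\subset A_i$.

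For compact convex sets $K_1,K_2\subset\R^3$, always assumed non-empty, we write
\[
h_i(v):=\max_{x\in K_i}\ip{x}{v},\qquad h:=\min\{h_1,h_2\}.
\]
Functions on $\Sp^2$ are identified with their positively $1$-homogeneous extensions, and we set
\[
L:=\Delta_{\Sp^2}+2 .
\]
Thus a function $\psi$ is subharmonic in $\R^3\setminus\{0\}$ if and only if $L\psi\ge0$ in the sense of distributions.

\medskip

\noindent We are concerned with the following form of the Plateau--Douglas problem:
\begin{equation}\label{problem}
\text{\emph{which pairs of Jordan curves $\Gamma_1,\Gamma_2\subset\R^3$ bound a connected minimal surface?}}
\end{equation}
The area condition of Douglas \cite{Do} is sufficient. As Nitsche stresses in \cite{Ni68}, it fails to be necessary already for two coaxial circles. The exact threshold is known in special cases in which the solutions are explicit, notably for two circles in parallel planes \cite{Ni64b}.

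Apart from these cases, the literature provides necessary conditions, in two main forms. The first is an enclosure condition, such as the cone theorem of Hildebrandt \cite{Hi} and its optimal version by Osserman and Schiffer \cite{OsSc}; see \cite[Chapter 4]{DHT}. The second bounds the separation of the curves by their size, and goes back to Nitsche \cite{Ni64a,Ni68}. For curves in parallel planes, Rossman \cite{Ro} showed that the distance between the planes is at most the larger diameter. Bernstein and Breiner \cite{BeBr} found the sharp bound in terms of lengths, and Tkachev \cite{Tk} recently replaced lengths by perimeters of convex hulls. A criterion of a different kind is due to Miura \cite{Mi}. The bounds of \cite{BeBr,Tk} are attained only by catenoids, so they do not locate the threshold for any other pair of curves.

For convex curves in parallel planes much is known about the solutions when they exist \cite{Sh,Lo,MeWh}. To our knowledge, however, no necessary and sufficient condition for existence was available even in this case. We prove that the following is one:
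\begin{equation}\label{crit}
\int_{\Sp^2}\min\{h_1,h_2\}\,Lu\ \ge\ 0\qquad\text{for every }u\in C^\infty(\Sp^2)\text{ with }u\ge0\text{ and }Lu\ge0 .
\end{equation}
Since $L$ annihilates linear functions, \eqref{crit} does not depend on the choice of the origin.

\begin{thm}\label{thm1}
Let $\Gamma_1,\Gamma_2$ be smooth Jordan curves of positive curvature in distinct parallel planes, and let $K_i=\conv\Gamma_i$. The following are equivalent.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item $\Gamma_1\cup\Gamma_2$ bounds a connected minimal surface.
\item $\Gamma_1\cup\Gamma_2$ bounds an embedded minimal annulus.
\item Condition \eqref{crit} holds.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (ii) implies (i). The other implications are Corollary \ref{necessary} and Proposition \ref{curves}.
\end{proof}

\noindent Behind this result there is a statement which needs no planarity and no smoothness.

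\begin{thm}\label{thm2}
Let $K_1,K_2\subset\R^3$ be disjoint compact convex sets. Then \eqref{crit} holds if and only if every pair of neighborhoods of $K_1$ and $K_2$ is joined by a minimal surface. In that case the surfaces can be chosen of genus zero.
\end{thm}

\begin{proof}
Necessity follows by applying Corollary \ref{necessary} to the $\ep$-neighborhoods of $K_1,K_2$ and letting $\ep\to0$. Sufficiency is Theorem \ref{sufficient}.
\end{proof}

\noindent Condition \eqref{crit} is concave in the pair $(h_1,h_2)$, because $\min\{a+a',b+b'\}\ge\min\{a,b\}+\min\{a',b'\}$. Hence Theorem \ref{thm1} gives at once the following.

\begin{cor}
Consider pairs of curves as in Theorem \ref{thm1}, lying in horizontal planes, with the first curve above the second. If $(\Gamma_1,\Gamma_2)$ and $(\Gamma_1',\Gamma_2')$ both bound connected minimal surfaces, then so do the boundaries of the discs $(1-\lambda)K_i+\lambda K_i'$, $i=1,2$, for every $\lambda\in[0,1]$. In particular, the translations of $\Gamma_1$ for which a solution exists form a convex set.
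\end{cor}

\noindent Our last result concerns arbitrary contours. Compared with the bound of \cite{Ro}, it assumes neither planarity nor a separating slab, and it controls the distance between the contours themselves.

\begin{thm}\label{thm3}
Let $X:M\to\R^n$ be a minimal surface with $\pa M=\pa_1M\sqcup\pa_2M$ as above. Set $B_i=X(\pa_iM)$, $r=\dist(B_1,B_2)$ and $d_i=\diam B_i$.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item If $n=3$, then $r^2\le\frac{12}{25}(d_1^2+d_2^2)$. In particular $r\le0.98\max\{d_1,d_2\}$.
\item If $M$ is an annulus and $n$ is arbitrary, then $r^2<\frac12(d_1^2+d_2^2)$. No smaller constant works for all $n$.
\end{enumerate}
\end{thm}

\begin{proof}
Combine Propositions \ref{distance}, \ref{annuli} and \ref{example}.
\end{proof}

\noindent We add some comments on the method and on what remains open.

\begin{remark}
The main tool is the mountain pass level of the height function $\ip{X}{v}$ between the two parts of the boundary. We show that it is a subharmonic function of $v$. Conversely, the largest subharmonic function below $h$ solves an obstacle problem, and its gradient is the required surface.

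The description of minimal surfaces by solutions of $L\psi=0$ is classical, see for instance \cite{RoTo}. Support functions of horizontal sections were used by Longinetti \cite{Lo} and, as viscosity subsolutions, by Tkachev \cite{Tk}. In their work on the Minkowski inequality, Li and Li \cite{LiLi} obtain a supersolution on the sphere of directions from the components of superlevel sets of height functions. This is the closest precedent that we know for Theorem \ref{subharmonic}. The passage from \eqref{crit} to a subsolution is a version of the duality between subharmonic functions and Jensen measures \cite{Ed}.
\end{remark}

\begin{remark}
For non-convex curves, condition \eqref{crit} for the convex hulls is still necessary, but we make no existence claim in \eqref{problem}. Theorem \ref{thm2} says that, up to arbitrarily small enlargements, no better obstruction can be read from the two convex hulls.
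\end{remark}

\begin{remark}
The catenoid shows that the constant $0.98$ in Theorem \ref{thm3} cannot be taken below $0.66$. We do not know its optimal value. We also do not know whether part (ii) extends to other topological types when $n\ge4$.
\end{remark}

\subsection*{Organization}
\noindent Section \ref{secnec} proves the necessity of \eqref{crit}. Section \ref{secsuf} proves its sufficiency, first for convex sets and then for convex curves. In Section \ref{secdist} we insert explicit test functions in \eqref{crit} and prove Theorem \ref{thm3}. Appendix \ref{app} contains the results of Meeks and White that we need, together with two technical lemmas.

\section{Pass levels and the necessary condition}\label{secnec}

\noindent Let $X:M\to\R^3$ be a minimal surface with $\pa M=\pa_1M\sqcup\pa_2M$. For $v\in\R^3$ we define the \emph{pass level}
\begin{equation}\label{pass}
\phi(v):=\sup_\gamma\ \min_{p\in\gamma}\ \ip{X(p)}{v},
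\end{equation}
where $\gamma$ ranges over the paths in $M$ from $\pa_1M$ to $\pa_2M$. The function $\phi$ is positively $1$-homogeneous and Lipschitz, with constant $\max|X|$. Translating $X$ adds a linear function to $\phi$. The aim of this section is the next theorem.

\begin{thm}\label{subharmonic}
The function $\phi$ is subharmonic in $\R^3\setminus\{0\}$.
\end{thm}

\noindent We first observe that every point above the pass level is attached to exactly one side of the boundary.

\begin{lemma}\label{color}
On the open set $\mathcal O=\{(p,v)\in M\times\R^3:\ip{X(p)}{v}>\phi(v)\}$ there is a locally constant function $c:\mathcal O\to\{1,2\}$ such that $c(p,v)=i$ whenever $p\in\pa_iM$.
\end{lemma}

\begin{proof}
Fix $v$, and let $V$ be a component of $\{\ip{X}{v}>\phi(v)\}$. The function $\ip{X}{v}$ attains its maximum over $\overline V$ at a point of $V$. If $V$ did not meet $\pa M$, this function would be constant on $V$ by the strong maximum principle. Then $V$ would be open and closed, so $V=M$, which is absurd. Hence $V$ meets $\pa M$. Being path connected, $V$ cannot meet both $\pa_1M$ and $\pa_2M$, by \eqref{pass}. For $p\in V$ we let $c(p,v)$ be the index $i$ such that $V$ meets $\pa_iM$.

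The set $V$ contains a compact connected set which is a neighborhood of $p$ and meets $\pa_iM$. By continuity of $\phi$, we have $\ip{X}{v'}>\phi(v')$ on this set for all $v'$ near $v$. So $c$ is locally constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{subharmonic}]
Otherwise there is a $C^2$ function $\chi$ touching $\phi$ from above at some $v_0\ne0$, with $\Delta\chi(v_0)<0$. By rotation and homogeneity we may take $v_0=(0,0,1)$. Since $\phi$ is linear along rays, $\pa_{33}\chi(v_0)\ge0$. Hence the function $\xi\mapsto\chi(\xi,1)$, $\xi\in\R^2$, has negative Laplacian at $0$.

After translating $X$, we may assume that this function and its gradient vanish at $0$. After a rotation about $v_0$, its Hessian at $0$ is diagonal, with entries $\lambda_1\ge\lambda_2$ and $\lambda_1+\lambda_2<0$. Choose $a,b$ with $\max\{\lambda_1,0\}<a<b<-\lambda_2$. Then, for some $\delta>0$,
\[
\phi(0,0,1)=0,\qquad \phi(\xi,1)\le\frac a2\xi_1^2-\frac b2\xi_2^2\quad\text{on }Q=[-\delta,\delta]^2 .
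\]
Write $X=(x,y,z)$, and define on $M\times Q$
\[
f(p,\xi):=x(p)\xi_1+y(p)\xi_2+z(p)-\frac a2\xi_1^2+\frac b2\xi_2^2 .
\]
If $f(p,\xi)>0$, then $(p,(\xi,1))\in\mathcal O$. Thus Lemma \ref{color} gives a locally constant function $c(p,\xi)$ on $\{f>0\}$.

Let $E=X^{-1}(0)$. At any $p_0\in E$ we have $f(p_0,(0,\pm\delta))>0$, and we set $c_\pm(p_0):=c(p_0,(0,\pm\delta))$. There are a neighborhood $W$ of $p_0$ and $\eta\in(0,\delta)$ such that
\begin{equation}\label{ends}
f>0\quad\text{and}\quad c=c_\pm(p_0)\qquad\text{on }W\times[-\eta,\eta]\times\{\pm\delta\}.
\end{equation}

\smallskip
\emph{Step 1: there is $p_0\in E$ with $c_+(p_0)\ne c_-(p_0)$.} Let $P=\{z\ge0\}\subset M$. Fix $s\in(0,1/a]$ with $s\max|X|\le\delta$, and put $\xi(p)=s(x(p),y(p))$. For $p\in P\setminus E$,
\[
f(p,\xi(p))\ge z+\frac s2(x^2+y^2)>0 .
\]
So $\bar c(p):=c(p,\xi(p))$ is defined and locally constant on $P\setminus E$. Since $\pa f/\pa\xi_2=y+b\xi_2$, the function $f(p,\cdot)$ does not decrease when $\xi_2$ moves from $sy$ to $\delta$ if $y\ge0$, or from $sy$ to $-\delta$ if $y\le0$. By \eqref{ends}, it follows that $\bar c(p)\in\{c_+(p_0),c_-(p_0)\}$ whenever $p\in P\setminus E$ is close to $p_0\in E$.

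Suppose that $c_+=c_-$ on all of $E$. Setting $\bar c=c_\pm$ on $E$, we obtain a locally constant function on $P$, equal to $i$ on $P\cap\pa_iM$. The two sets $\{\bar c=i\}\cup\pa_iM$ are then compact and disjoint, so they have disjoint open neighborhoods. For small $\ep>0$, these neighborhoods cover $\{z\ge-\ep\}$. Hence no path from $\pa_1M$ to $\pa_2M$ lies in $\{z\ge-\ep\}$. This contradicts $\phi(0,0,1)=0$.

\smallskip
\emph{Step 2: a barrier at $p_0$.} Fix $p_0$ as in Step 1. It is an interior point of $M$, since on $\pa_iM$ both $c_+$ and $c_-$ equal $i$. Let
\[
F(x,y,z):=z+\frac{x^2}{2a}-\frac{y^2}{2b}.
\]
For $p\in W$ with $|x(p)|\le a\eta$ and for $|\xi_2|\le\delta$, we have
\[
f\big(p,(x/a,\xi_2)\big)=F(X(p))+\frac b2\Big(\xi_2+\frac yb\Big)^2 .
\]
If $F(X(p))>0$, then $c(p,\cdot)$ is constant on the segment $\{x/a\}\times[-\delta,\delta]$, and \eqref{ends} gives $c_+(p_0)=c_-(p_0)$. Therefore $F\circ X\le0$ near $p_0$, with equality at $p_0$.

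\smallskip
\emph{Step 3: conclusion.} Let $G=F+F^2/(2a)$. Then $G\circ X$ also has a local maximum at $p_0$, and
\[
D^2G(0)=\operatorname{diag}(1/a,-1/b,1/a).
\]
The trace of this matrix on any $2$-plane is at least $1/a-1/b>0$. Hence $D^2G$ has positive trace on all $2$-planes near the origin. Since $X$ is harmonic and weakly conformal, $\Delta(G\circ X)\ge0$ near $p_0$, with strict inequality where $dX\neq0$. By the strong maximum principle, $dX$ vanishes near $p_0$. So $X$ is constant, a contradiction.
\end{proof}

\begin{cor}\label{necessary}
If two compact convex sets $K_1,K_2\subset\R^3$ are joined by a minimal surface, then \eqref{crit} holds.
\end{cor}

\begin{proof}
Every path in \eqref{pass} has an endpoint mapped into $K_1$ and an endpoint mapped into $K_2$, so $\phi\le h$. For $u$ as in \eqref{crit}, Theorem \ref{subharmonic} gives $\int h\,Lu\ge\int\phi\,Lu\ge0$.
\end{proof}

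\section{Obstacle problem and existence results}\label{secsuf}

\noindent In this section we prove the converse.

\begin{thm}\label{sufficient}
Let $K_1,K_2\subset\R^3$ be disjoint compact convex sets satisfying \eqref{crit}. Then any neighborhoods $U_1\supset K_1$ and $U_2\supset K_2$ are joined by a minimal surface of genus zero.
\end{thm}

\noindent We first produce a subsolution, and then a surface. In the last subsection we pass from convex sets to prescribed boundary curves.

\subsection{Existence of subsolutions}

\begin{lemma}\label{duality}
If \eqref{crit} holds, then for every $\ep>0$ there is $\psi\in C^\infty(\Sp^2)$ with $L\psi>0$ and $\psi<h+\ep$.
\end{lemma}

\begin{proof}
Consider the open convex cone
\[
\mathcal U=\big\{(f,g)\in C(\Sp^2)^2:\ \psi<f\text{ and }L\psi>g\text{ for some }\psi\in C^\infty(\Sp^2)\big\},
\]
and suppose that $(h+\ep,0)\notin\mathcal U$. By the Hahn--Banach theorem there are signed measures $\mu,\nu$, not both zero, such that
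\[
\int f\,d\mu-\int g\,d\nu\ge0\quad\text{on }\overline{\mathcal U},\qquad \int(h+\ep)\,d\mu\le0 .
\]
The closure $\overline{\mathcal U}$ contains $(f,0)$ and $(0,-f)$ for every continuous $f\ge0$. It also contains $\pm(\psi,L\psi)$ for every smooth $\psi$. Hence $\mu\ge0$, $\nu\ge0$ and $L\nu=\mu$.

By \eqref{crit} and Lemma \ref{smoothing} we have $\int h\,d\mu\ge0$, so $\mu=0$. Testing $L\nu=0$ with the constant function $1$ gives $\nu=0$, a contradiction.
\end{proof}

\subsection{Construction of the surface}

\begin{proof}[Proof of Theorem \ref{sufficient}]
We may assume that $U_1,U_2$ are open, convex and disjoint. By Lemma \ref{smoothing}, for every $\ep>0$ there are compact convex sets whose support functions are smooth on $\Sp^2$ and lie between $h_i+\ep$ and $h_i+2\ep$. For small $\ep$ they are contained in $U_1,U_2$, and we replace $K_1,K_2$ by these sets. In view of Lemma \ref{duality}, we may therefore assume that $h_1,h_2$ are smooth in $\R^3\setminus\{0\}$ and that some subharmonic function lies below $h$.

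Let $\Phi$ be the supremum of all subharmonic functions on $\R^3\setminus\{0\}$ which lie below $h$. Its upper semicontinuous regularization is subharmonic and lies below $h$, so $\Phi$ is itself subharmonic. By the scale invariance of the problem, $\Phi$ is positively $1$-homogeneous. If $\Phi(v)<h(v)$, then the Poisson modification of $\Phi$ on a small ball about $v$ still lies below $h$. Hence $\Phi$ is harmonic on the open set $\{\Phi<h\}$. Set
\[
Z_i:=\{v\in\Sp^2:\Phi(v)=h_i(v)\},\qquad \Omega:=\Sp^2\setminus(Z_1\cup Z_2),\qquad X:=\nabla\Phi|_\Omega .
\]
The sets $Z_i$ are compact, since $\Phi\le h_i$ and $\Phi$ is upper semicontinuous.

The components of $\nabla\Phi$ are harmonic and $0$-homogeneous, so $X$ is harmonic on $\Omega$. At $v\in\Omega$ the matrix $D^2\Phi(v)$ annihilates $v$, and it is symmetric and trace free on $v^\perp$. So $X$ is weakly conformal. Euler's identity reads $\Phi(v)=\ip{X(v)}{v}$.

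\smallskip
\emph{Step 1: $Z_1\cap Z_2=\emptyset$.} Suppose that $v_0\in Z_1\cap Z_2$. Near $v_0$,
\[
\Phi(v)\le h(v)=\Phi(v_0)+\min_{i=1,2}\ip{\nabla h_i(v_0)}{v-v_0}+O(|v-v_0|^2).
\]
The vectors $\nabla h_i(v_0)\in K_i$ are distinct. So the average of $\Phi$ over $B_\rho(v_0)$ is at most $\Phi(v_0)-c\rho+O(\rho^2)$ for some $c>0$. This contradicts the mean value inequality.

\smallskip
\emph{Step 2: $\dist(X(v),K_i)\to0$ as $v\in\Omega$ approaches $Z_i$.} Let $v_0\in Z_i$ be closest to $v$, and let $\rho=|v-v_0|$ be small. By Step 1, $v_0$ is also a closest point of $Z_1\cup Z_2$, so $\Phi$ is harmonic in $B_{\rho/2}(v)$.

The function $h_i-\Phi$ is non-negative and vanishes at $v_0$. Since $\Phi$ is subharmonic and $h_i$ is smooth, its average over $B_{2\rho}(v_0)$ is at most $C\rho^2$. Let $\ell$ be the first order Taylor polynomial of $h_i$ at $v_0$. Then the average of $|\Phi-\ell|$ over $B_{\rho/2}(v)\subset B_{2\rho}(v_0)$ is at most $C\rho^2$. The gradient estimate for harmonic functions gives
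\[
|X(v)-\nabla h_i(v_0)|\le C\rho,
\]
and $\nabla h_i(v_0)\in K_i$.

\smallskip
\emph{Step 3: $Z_1$ and $Z_2$ are non-empty.} If both are empty, then $X$ is harmonic on $\Sp^2$, hence equal to a constant $p$. Then $\ip{p}{\cdot}=\Phi\le h$, so $p\in K_1\cap K_2$, which is impossible.

Suppose now that, say, $Z_2=\emptyset\neq Z_1$. As $K_1,K_2$ are disjoint, there is $e\in\Sp^2$ with
\[
h_2(e)<m:=\min_{x\in K_1}\ip{x}{e}.
\]
By Step 2 and the maximum principle, $\ip{X}{e}\ge m$ on $\Omega$. So $\Phi(e)=\ip{X(e)}{e}\ge m$ if $e\in\Omega$, while $\Phi(e)=h_1(e)\ge m$ if $e\in Z_1$. Both cases contradict $\Phi\le h_2$.

\smallskip
\emph{Step 4: conclusion.} The interior of a shortest geodesic from $Z_1$ to $Z_2$ lies in a component $\Omega_0$ of $\Omega$. By Step 2, it contains points $v_1,v_2$ with $X(v_i)\in U_i$. Take a smooth compact connected domain $M\subset\Omega_0$ which contains $v_1,v_2$ and whose boundary is close to $\pa\Omega_0$. By Steps 1 and 2, each component of $\pa M$ is mapped into $U_1$ or into $U_2$. Both cases occur, because $X(M)\subset\conv X(\pa M)$ and $X(M)$ meets both sets. Thus $X|_M$ joins $U_1$ and $U_2$.
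\end{proof}

\subsection{Convex curves in parallel planes}

\begin{prop}\label{curves}
Let $\Gamma_1,\Gamma_2$ be as in Theorem \ref{thm1}. If \eqref{crit} holds, then $\Gamma_1\cup\Gamma_2$ bounds an embedded minimal annulus.
\end{prop}

\begin{proof}
Say $\Gamma_1\subset\{x_3=l\}$ and $\Gamma_2\subset\{x_3=-l\}$, with $l>0$. For small $\ep>0$, Theorem \ref{sufficient} gives a minimal surface $X:M\to\R^3$ of genus zero which joins the $\ep$-neighborhoods of $K_1$ and $K_2$. Its image lies in the $\ep$-neighborhood of $\conv(K_1\cup K_2)$.

Choose $l'\in(l-2\ep,l-\ep)$ such that $\pm l'$ are regular values of $X_3$. As $M$ is connected, some component $M'$ of $\{|X_3|\le l'\}$ meets both levels $\pm l'$. Its boundary is mapped to within distance $C\ep$ of $K_1\cup K_2$, where $C$ depends only on the curves.

The dilated surface $(l/l')X|_{M'}$ has its boundary in the two original planes. This boundary is enclosed by the outer parallel curves $\Gamma_i^\ep$ of $\Gamma_i$ at distance $C'\ep$, with $C'$ independent of $\ep$. By Theorem \ref{MW}(i), $\Gamma_1^\ep\cup\Gamma_2^\ep$ bounds an embedded minimal annulus. Since $\Gamma_i^\ep\to\Gamma_i$ smoothly as $\ep\to0$, Theorem \ref{MW}(ii) completes the proof.
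\end{proof}

\section{Distance estimates}\label{secdist}

\noindent We now turn to arbitrary contours. We keep the notation $B_i,r,d_i$ of Theorem \ref{thm3}, and we put
\[
D^2:=\tfrac12(d_1^2+d_2^2).
\]

\subsection{Explicit test functions}

Let $\Omega\subset\Sp^2$ be a smooth domain carrying a positive solution of $Lu=0$ with zero boundary values. Extend $u$ by zero. Then $Lu$ is the non-negative measure $|\nabla u|\,d\mathcal H^1$ on $\pa\Omega$. By Lemma \ref{smoothing}, condition \eqref{crit} implies
\begin{equation}\label{domain}
\int_{\pa\Omega}\min\{h_1,h_2\}\,|\nabla u|\,d\mathcal H^1\ge0 .
\end{equation}
Let $t_0$ be the positive root of $t\tanh t=1$. We have $11/10<t_0<6/5$; the upper bound amounts to $e^{12/5}>11$.

\begin{cor}\label{tests}
Let $X:M\to\R^3$ be as in Theorem \ref{thm3}, and let $e\in\Sp^2$.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item If $\pi$ is the orthogonal projection onto $e^\perp$, then
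\[
\Per\big(\conv\pi(B_1\cup B_2)\big)\le\Per\big(\conv\pi B_1\big)+\Per\big(\conv\pi B_2\big).
\]
\item There are $x\in B_1$ and $y\in B_2$ with $\ip{x-y}{e}\le|x-y|/\cosh t_0$.
\end{enumerate}
\end{cor}

\begin{proof}
By Corollary \ref{necessary}, inequality \eqref{domain} holds for $K_i=\conv B_i$. Write $s=\ip{v}{e}$.

For (i), take the hemisphere $\{s>0\}$ and $u=s$. The claim follows from $\min\{h_1,h_2\}=h_1+h_2-\max\{h_1,h_2\}$ and Cauchy's formula for the perimeter.

For (ii), take the band $\{|s|<\tanh t_0\}$ and $u=1-s\artanh s$, which solves $((1-s^2)u')'+2u=0$. Here $|\nabla u|$ is constant on the boundary. The boundary consists of the points $\pm(\theta-e\sinh t_0)/\cosh t_0$, where $\theta\perp e$ and $|\theta|=1$. We use $h\le h_1$ on one boundary circle and $h\le h_2$ on the other. Then \eqref{domain} yields some $\theta$ such that
\[
0\le h_1(\theta-e\sinh t_0)+h_2(-\theta+e\sinh t_0)=\max_{x\in B_1,\,y\in B_2}\ip{x-y}{\theta-e\sinh t_0}.
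\]
For a maximizing pair, $|\pi(x-y)|\ge\ip{x-y}{e}\sinh t_0$, which gives (ii).
\end{proof}

\begin{remark}
Part (ii) is sharp for the catenoid $\{x_1^2+x_2^2=\cosh^2x_3,\ |x_3|\le t_0\}$. It contains the cone theorem of \cite{OsSc}, but it involves only the directions of the chords from $B_2$ to $B_1$, and no common vertex. This is what allows us to use it below.
\end{remark}

\begin{prop}\label{distance}
If $n=3$, then $r^2\le\frac23t_0^2D^2\le\frac{12}{25}(d_1^2+d_2^2)$.
\end{prop}

\begin{proof}
Let $\kappa=1-3/(2t_0^2)$. The bounds on $t_0$ give $-1/3<\kappa<0$. Suppose that $r^2>\frac23t_0^2D^2$, that is, $r^2-D^2>\kappa r^2$. For $x,x'\in B_1$ and $y,y'\in B_2$ we have
\[
\ip{x-y}{x'-y'}=\tfrac12\big(|x-y'|^2+|x'-y|^2-|x-x'|^2-|y-y'|^2\big)\ge r^2-D^2>\kappa\,|x-y|\,|x'-y'|.
\]
So any two elements of the compact set $A=\{(x-y)/|x-y|:x\in B_1,\ y\in B_2\}$ have scalar product larger than $\kappa$.

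We now argue as in Jung's theorem. A convex combination $w=\sum_{j=1}^m\lambda_j\omega_j$ of $m\ge2$ elements of $A$ satisfies
\[
|w|^2>\kappa+\frac{1-\kappa}{m}.
\]
For $m=4$ the right-hand side is positive, so $0\notin\conv A$ by Carath\'eodory's theorem. The point $w\in\conv A$ closest to the origin lies in a supporting plane, and is therefore a combination of three elements of $A$. Hence
\[
|w|^2>\frac{1+2\kappa}{3}=1-\frac1{t_0^2}=\frac1{\cosh^2t_0}.
\]
With $e=w/|w|$, we get $\ip{\omega}{e}\ge|w|>1/\cosh t_0$ for all $\omega\in A$. This contradicts Corollary \ref{tests}(ii).
\end{proof}

\subsection{Annuli in arbitrary codimension}

Theorem \ref{subharmonic} is specific to $\R^3$. For annuli we replace it by a Fourier expansion, as in the classical works \cite{Ni64a,OsSc}. Set
\[
C(t):=\frac{t^2}{\cosh^2t},\qquad S(t):=\frac{t^2}{\sinh^2t}.
\]

\begin{prop}\label{annuli}
If $M$ is an annulus, then $r^2<D^2$ for every $n$.
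\end{prop}

\begin{proof}
We may take $M=[-T,T]\times(\R/2\pi\mathbb Z)$, with coordinates $(t,\theta)$. Let $a_k,b_k\in\mathbb C^n$ be the Fourier coefficients of $X(T,\cdot)$ and $X(-T,\cdot)$, and put
\[
c=a_0-b_0,\qquad p_k=\tfrac12(a_k+b_k),\qquad q_k=\tfrac12(a_k-b_k).
\]
Below, all sums run over $k\neq0$. The mean of $X(t,\cdot)$ is affine in $t$, with slope $c/(2T)$. Its $k$-th Fourier coefficient is
\[
p_k\frac{\cosh kt}{\cosh kT}+q_k\frac{\sinh kt}{\sinh kT}.
\]
Averaging $|X_t|^2=|X_\theta|^2$ over the circle $t=0$, we obtain
\begin{equation}\label{hopf}
\frac{|c|^2}{4}+\sum S(kT)|q_k|^2=\sum C(kT)|p_k|^2 .
\end{equation}
In particular some $p_k$ with $k\ne0$ is non-zero, since $X$ is not constant.

Let $s\in\R$. Averaging $|X(T,\theta\pm s)-X(-T,\theta)|^2$ over $\theta$ and over the sign gives
\[
r^2\le|c|^2+2\sum\Big(|p_k|^2(1-\cos ks)+|q_k|^2(1+\cos ks)\Big).
\]
Averaging $|X(\pm T,\theta+s)-X(\pm T,\theta)|^2$ in the same way gives
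\[
D^2\ge2\sum\big(|p_k|^2+|q_k|^2\big)(1-\cos ks).
\]
Put $s=T\sigma/\sqrt3$, and let $\mu,\nu$ be the measures of Lemma \ref{measures}. We integrate the first inequality with respect to $d\nu(\sigma)$ and the second with respect to $d\mu(\sigma)$. Subtracting, and eliminating $|c|^2$ by \eqref{hopf}, we find
\[
r^2-D^2\le2\sum|p_k|^2\,\big(2C+\hat\mu-\hat\nu\big)(kT)+2\sum|q_k|^2\,\big(\hat\mu+\hat\nu-2S\big)(kT).
\]
The right-hand side is negative by Lemma \ref{measures}.
\end{proof}

\begin{prop}\label{example}
For every $N\ge2$ there is an embedded minimal annulus in $\R^{4N-1}$ with $r^2/D^2\ge(N-1)/(N+5)$.
\end{prop}

\begin{proof}
Let $m$ be a positive integer. For $1\le j\le N-1$, set
\[
\alpha_j=\sqrt{2(1-j/N)},\qquad f_j(t)=\alpha_j\frac{\sinh(jm(1+t))}{\sinh(2jm)}.
\]
For $|t|\le1$, consider the harmonic embedding
\[
X(t,\theta)=\Big(e^{i\theta}\cosh t,\ \lambda t,\ \big(f_j(t)e^{ijm\theta}\big)_j,\ \big(f_j(-t)e^{ijm\theta}\big)_j\Big),\qquad\lambda>0 .
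\]
It satisfies $\ip{X_t}{X_\theta}=0$ and
\[
|X_t|^2-|X_\theta|^2=\lambda^2-1+2\sum_j\frac{\alpha_j^2j^2m^2}{\sinh^2(2jm)}.
\]
For large $m$ we can choose $\lambda>0$ so that this vanishes. Then $X$ is minimal.

We have $f_j(1)=\alpha_j$ and $f_j(-1)=0$, so $r^2\ge2\sum_j\alpha_j^2=2(N-1)$. Positivity of the Fej\'er kernel gives $\sum_j\alpha_j^2\cos js\ge-1$ for all $s$. Hence $d_i^2\le4\cosh^21+2N\le2N+10$.
\end{proof}

\appendix

\section{Auxiliary results}\label{app}

\noindent The following facts are used only in Proposition \ref{curves}. The second one is a consequence of the properness of the map which sends an embedded minimal annulus to its boundary.

\begin{thm}[Meeks--White {\cite[Section 2]{MeWh}}]\label{MW}
Fix two distinct parallel planes. Consider pairs $(\Gamma_1,\Gamma_2)$ of smooth Jordan curves of positive curvature, one in each plane, and let $K_i=\conv\Gamma_i$.
\begin{enumerate}[label={\normalfont(\roman*)}]
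\item If there is a compact connected branched minimal surface whose boundary lies in $K_1\cup K_2$ and meets both discs, then $\Gamma_1\cup\Gamma_2$ bounds an embedded minimal annulus.
\item The set of pairs which bound an embedded minimal annulus is closed under smooth convergence.
\end{enumerate}
\end{thm}

\begin{lemma}[Smoothing]\label{smoothing}
The support function of a compact convex set is a uniform limit on $\Sp^2$ of smooth support functions. Moreover, if \eqref{crit} holds and $\mu,\nu$ are non-negative measures with $L\nu=\mu$, then $\int h\,d\mu\ge0$.
\end{lemma}

\begin{proof}
Average over rotations, using a smooth non-negative approximate identity on $SO(3)$. This operation produces smooth functions and commutes with $L$. It preserves non-negativity, and it preserves the convexity of $1$-homogeneous extensions. The averages converge uniformly for continuous functions and weakly for measures. The first claim follows. For the second, apply \eqref{crit} to the averages of $\nu$ and pass to the limit.
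\end{proof}

\noindent For a finite signed measure $\mu$ on $\R$ we write $\hat\mu(t)=\int\cos(t\sigma/\sqrt3)\,d\mu(\sigma)$.

\begin{lemma}\label{measures}
There are probability measures $\mu,\nu$ on $\R$ such that, for all $t\neq0$,
\[
\hat\nu(t)-\hat\mu(t)>2C(t),\qquad \hat\nu(t)+\hat\mu(t)\le2S(t).
\]
\end{lemma}

\begin{proof}
Put $w=t^2/3$. We define, by their densities,
\[
\nu=\frac{2}{3\sqrt\pi}e^{-4\sigma^2/9},\qquad \beta=\frac3{16}\big(1+|\sigma|-\sigma^2\big)e^{-|\sigma|},\qquad \mu=\nu-2\beta .
\]
Direct integration gives
\[
\hat\nu=e^{-9w/16},\qquad\hat\beta=\frac{3w}{(1+w)^3}=\frac{t^2}{(1+t^2/3)^3}.
\]
In particular $\nu$ and $\mu$ have total mass $1$. From $1+x\le e^x$ and $\sqrt\pi<16/9$ we get $2\beta\le\frac38e^{-\sigma^2}\le\nu$, so $\mu\ge0$.

The first inequality says that $\hat\beta>C$. It holds because
\[
\cosh^2t\ge1+t^2+\frac{t^4}{3}+\frac{2t^6}{45}>\Big(1+\frac{t^2}{3}\Big)^3 .
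\]

The second inequality says that $\hat\nu-\hat\beta\le S$. Recall that $\sinh y/y\le e^{y^2/6}$, so $S\ge e^{-w}$. It is therefore enough to show that, with $y=7w/32$,
\[
H(w):=\frac{(1+w)^3}{w}\big(e^{-9w/16}-e^{-w}\big)=\frac7{16}(1+w)^3e^{-25w/32}\,\frac{\sinh y}{y}\le3\qquad\text{for }w>0 .
\]
If $w\le4$, then $y^2/6\le49w/1536$. With $\lambda=0.749$, this gives
\[
H(w)\le\frac7{16}(1+w)^3e^{-\lambda w}\le\frac7{16}\Big(\frac3\lambda\Big)^3e^{\lambda-3}<\frac7{16}\cdot6.8<3 .
\]
If $w\ge4$, we use $\coth y-1/y<\min\{1,y/3\}$ in
\[
(\log H)'=\frac3{1+w}-\frac{25}{32}+\frac7{32}\Big(\coth y-\frac1y\Big).
\]
The right-hand side is at most $\frac35-\frac{25}{32}+0.08<0$ on $[4,5]$, and at most $\frac12-\frac9{16}<0$ on $[5,\infty)$. Hence $H(w)\le H(4)<3$.
\end{proof}

\end{document}
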